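\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wTCD}{\mathsf{wTCD}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

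\title{Optimal transport and the distributional Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the distributional solutions of the Einstein equations by optimal transport. The metric is only assumed to be H\"older continuous with square integrable first derivatives, and the energy-momentum tensor may be a measure. The previous characterization, due to Mondino and Suhr, needs a $C^2$ metric. In the same class we prove that distributional lower bounds on the time-like Ricci curvature are equivalent to displacement convexity of the entropy. In particular, for globally hyperbolic Lipschitz space-times they are equivalent to the weak time-like curvature-dimension condition, with no non-branching assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Optimal transport detects Ricci curvature through the behaviour of the entropy along transport geodesics. This principle was first established on Riemannian manifolds \cite{CMS,vRS}, and was carried over to space-times by McCann \cite{McC} and Mondino--Suhr \cite{MS}. The main theorem of \cite{MS} goes beyond lower bounds: it expresses the full Einstein equations
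\[
\Ric-\tfrac12{\rm Scal}\,g+\Lambda g=8\pi T
\]
through second differences of the entropy. Its proof relies on the exponential map and on Jacobi fields, and requires $g\in C^2$.

Many solutions of physical interest are rougher. Impulsive waves and thin shells have Lipschitz metrics, and a gravitational wave of finite energy need only have a square integrable connection. As Geroch and Traschen observed \cite{GT}, the equations keep a distributional meaning for $g\in C^0\cap W^{1,2}_{\loc}$. The purpose of this paper is to obtain an optimal transport formulation in that class, provided $g$ is H\"older continuous with some positive exponent. In dimension $n\ge3$ we write the equations in the equivalent form
\begin{equation}\label{eq:E}
\Ric=\tilde T,\qquad \tilde T:=8\pi T+\frac{2\Lambda-8\pi\tr_gT}{n-2}\,g .
\end{equation}

\subsection{Statement of the main results}

Throughout, $M$ is a smooth manifold of dimension $n\ge2$ and $g$ is a time-oriented Lorentzian metric of signature $(-+\dots+)$ with
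\begin{equation}\label{eq:reg}
g\in C^{0,\alpha}_{\loc}\cap W^{1,2}_{\loc}\qquad\text{for some }\alpha\in(0,1].
\end{equation}
We assume strong causality, which can always be arranged by passing to a small neighbourhood of a point. Let $\cC\subset TM$ be the closed future cone and $k:\Int(\cC)\to\R$ a continuous function. For a symmetric tensor distribution $S$ we write $S\ge k$ if $S(V,V)\ge k(V)$ in distributions for every smooth local vector field $V$ with values in $\Int(\cC)$. We call $S$ \emph{bounded below} if this holds for some $k$. Locally bounded tensors are bounded below, and so are measures that are non-negative in time-like directions.

For $p\in(0,1)$ and an absolutely continuous curve $\gamma$ on a compact interval $I$, set
\[
\cL_p(v):=\begin{cases}-\frac1p(-g(v,v))^{p/2}&v\in\cC,\\+\infty&\text{otherwise,}\end{cases}
\qquad \cA(\gamma):=\int_I\cL_p(\dot\gamma_t)\,dt .
\]
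A \emph{plan} is a probability measure $\Pi$ on such curves, and $\mu_t$ denotes the law of $\gamma_t$. It is \emph{optimal} if $\int\cA\,d\Pi$ is finite and minimal among plans with the same two end marginals. An optimal plan is \emph{regular} if it is concentrated on a compact subset of $C^1(I,M)$ made of time-like curves. It \emph{has bounded ends} if its end marginals have bounded densities with respect to $\vol_g$. We put $\Ent(\rho\,\vol_g):=\int\rho\log\rho\,d\vol_g$, with $\Ent:=+\infty$ on all other measures, and $e(t):=\Ent(\mu_t)$.

We say that \emph{the entropy is $k$-convex} if, along every regular plan with bounded ends, $e$ is finite and continuous on $I$ and
\[
e''(t)\ge\int k(\dot\gamma_t)\,d\Pi(\gamma)\qquad\text{in distributions.}
\]
It is \emph{semiconvex} if it is $k$-convex for some $k$.

Next we describe the transports that measure the curvature. A \emph{test datum} consists of a chart $O\subset\R^n$, a vector $v\in\R^n$ and a radius $\lambda>0$ such that all vectors of $\bar B_\lambda(v)$ are future time-like on $O$. Let $\Gamma_r(x)$ be the Christoffel symbols of the averaged metric $x\mapsto\fint_{B_r(x)}g$. The map
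\[
\Psi_{x,r}(y):=x+ry-\tfrac{r^2}{2}\,\Gamma_r(x)(y,y)
\]
replaces normal coordinates at scale $r$. Put
\[
B^\pm:=\Psi_{x,r}(B_\lambda(\pm v)),\qquad B^0:=\Psi_{x,r}(B_{\lambda/2}(0)).
\]
A \emph{test plan} is an optimal plan on $[-r,r]$ from the normalized volume of $B^-$ to that of $B^+$. Its \emph{core} is its normalized restriction to $\{\gamma_0\in B^0\}$. If $\nu_t$ are the marginals of the core, we define
\begin{equation}\label{eq:Theta}
\Theta_r(x):=\frac1{r^2}\Big[\Ent(\nu_{-r})+2\log\vol_g(B^0)+\Ent(\nu_r)\Big].
\end{equation}
Note that $\Ent(\nu_0)\ge-\log\vol_g(B^0)$, with equality exactly when $\nu_0$ is uniform on $B^0$. So \eqref{eq:Theta} is a second difference of the entropy in which the midpoint is assigned its least possible value. We will see that if the entropy is semiconvex, then for small $r$ the test plan exists, is regular and is unique.

\begin{theorem}\label{thm:main}
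Let $g$ satisfy \eqref{eq:reg} and let $\tilde T$ be a symmetric tensor distribution that is bounded below. The following are equivalent.
\begin{enumerate}
\item The Einstein equations $\Ric=\tilde T$ hold in distributions.
\item For every $p\in(0,1)$ the entropy is semiconvex and, for every test datum,
\begin{equation}\label{eq:lim}
\Theta_r\longrightarrow\tilde T(v,v)\qquad\text{in }\mathcal D'(O)\text{ as }r\downarrow0 .
\end{equation}
\item The assertion in {\rm(2)} holds for some $p\in(0,1)$.
\end{enumerate}
Suppose that these conditions hold. If $\tilde T\in L^1_{\loc}$, then \eqref{eq:lim} holds in $L^1_{\loc}(O)$. If $\tilde T$ is continuous, then also
\begin{equation}\label{eq:MS}
\frac{\Ent(\nu_{-r})-2\Ent(\nu_0)+\Ent(\nu_r)}{r^2}\longrightarrow\tilde T(v,v)\qquad\text{in }L^1_{\loc}(O).
\end{equation}
If in addition $g\in C^1$, both limits are locally uniform.
\end{theorem}

The lower bound half of the theorem is a characterization in its own right.

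\begin{theorem}\label{thm:lower}
Let $g$ satisfy \eqref{eq:reg} and let $k:\Int(\cC)\to\R$ be continuous. The following are equivalent.
\begin{enumerate}
\item $\Ric\ge k$ in distributions.
\item For every $p\in(0,1)$ and every regular plan with bounded ends, $e$ is finite and continuous, and
\begin{equation}\label{eq:CD}
e''(t)\ge\frac{e'(t)^2}{n}+\int k(\dot\gamma_t)\,d\Pi(\gamma).
\end{equation}
\item For some $p\in(0,1)$ the entropy is $k$-convex.
\end{enumerate}
In this case, for every such plan and every $t\in I$, the curve $\gamma$ is $\Pi$-a.s.\ a function of $\gamma_t$.
\end{theorem}

For Lipschitz metrics we deduce that the synthetic condition of Cavalletti--Mondino \cite{CM}, recalled in Appendix \ref{app:B}, coincides with the analytic one.

\begin{corollary}\label{cor:TCD}
Let $(M,g)$ be globally hyperbolic with $g$ locally Lipschitz, and let $K\in\R$. The following are equivalent.
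\begin{enumerate}
\item $\Ric(V,V)\ge-Kg(V,V)$ in distributions, for all smooth time-like $V$.
\item $\wTCD^e_p(K,n)$ holds for every $p\in(0,1)$.
\item $\wTCD^e_p(K,N)$ holds for some $p\in(0,1)$ and $N\in[n,\infty]$.
\end{enumerate}
\end{corollary}

\begin{remark}[Comparison with the smooth formulation]
Formula \eqref{eq:MS} is that of \cite[Theorem 1.1]{MS}, but the transports differ. There the midpoint is exactly uniform on a set of size $r^4$. Here the sets have size comparable to $r$, and for continuous $\tilde T$ the midpoint is uniform up to an error $o(r^2)$ in entropy, in the sense of $L^1_{\loc}$.
\end{remark}

\begin{remark}[What remains open]
We do not reach the whole Geroch--Traschen class, which corresponds to $\alpha=0$. H\"older continuity is what keeps velocities and gradients away from the light cone in Lemmas \ref{lem:min} and \ref{lem:res}. We do not know whether Theorem \ref{thm:main} has a counterpart without it.
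\end{remark}

\subsection{Outline of the argument}

The metric is never smoothed. To obtain convexity we regularize the Kantorovich potentials instead, with the resolvent of the nonlinear $q$-Box operator, which is elliptic on functions with time-like gradient. By a Bochner inequality, the resolvent preserves subsolutions of the Hamilton--Jacobi equation up to a curvature term (Proposition \ref{prop:ric}). This replaces the Riccati equation for Jacobi fields. A duality argument then shows that the entropy lies above its tangents along every short optimal plan (Proposition \ref{prop:narrow}).

For the converse, and for \eqref{eq:lim}, we study the test plans. Convexity bounds their densities from above. The gap in this bound has, after averaging, a second time derivative given by the Ricci tensor, up to errors that are quadratic in the Christoffel symbols (Proposition \ref{prop:exp}). In the coordinates $\Psi_{x,r}$ these errors are $o(r^2)$ on average in $x$, precisely because $\partial g\in L^2_{\loc}$.

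\subsection{An example: plane waves}

Consider, on a small domain,
\[
g=-2\,du\,dw+\Omega(u)^2\big(e^{2b(u)}dx^2+e^{-2b(u)}dy^2\big).
\]
The only non-zero Ricci component is $R_{uu}=-2(\Omega''/\Omega+b'^2)$. For any $b\in W^{1,2}$, a positive solution of $\Omega''+b'^2\Omega=0$ gives a vacuum metric satisfying \eqref{eq:reg} with $\alpha=1/2$. It is Lipschitz only if $b'$ is bounded. The choice $b=\operatorname{artanh}u_+$, $\Omega=(1-u_+^2)^{1/2}$ is Penrose's impulsive wave. Theorem \ref{thm:main} gives $\Theta_r\to0$ in $L^1_{\loc}$ for all these metrics. If instead $\Omega''+b'^2\Omega=-\Omega\,\mathsf m$ for a measure $\mathsf m\ge0$ in $u$, we obtain null dust, and $\Theta_r\to2(v^u)^2\mathsf m$, singular part included.

\subsection{Related literature}

\subsubsection{Riemannian metrics of low regularity}
Distributional and synthetic lower Ricci bounds were compared by Kunzinger--Oberguggenberger--Vickers \cite{KOV}. Mondino--Ryborz \cite{MR} proved their equivalence for $g\in C^0\cap W^{1,2}_{\loc}$, using the theory of the linear heat flow. Upper bounds through entropy go back to Sturm \cite{St}.

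\subsubsection{Lorentzian metrics of low regularity}
The passage from distributional to synthetic lower bounds was studied by Braun--Calisti \cite{BC} for $C^1$ and $C^{1,1}$ metrics. The closest earlier result is due to Braun--S\'alamo Candal \cite{BS}. For globally hyperbolic Lipschitz metrics they obtain the time-like measure contraction property, and the curvature-dimension condition under an additional non-branching hypothesis.

Mondino--Ryborz--S\"amann \cite{MRS} prove the curvature-dimension condition for uniform limits of suitable smooth metrics, including impulsive waves. They also verify the synthetic upper bound of \cite{MS} for waves on a flat background whose profile satisfies $\Delta\mathfrak h\ge c|D^2\mathfrak h|$, a condition that in vacuum forces $D^2\mathfrak h=0$. To our knowledge, neither the implication from synthetic to distributional bounds nor a characterization of the Einstein equations was known below $C^2$.

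\subsubsection{Origin of the tools}
The $q$-Box operator and its Bochner identity appear in \cite{MS}. Its ellipticity was brought out and exploited in \cite{BBC,BGMOS}. The commutation of the heat flow with the Hamilton--Jacobi equation, and its link with displacement convexity, are known in the linear Riemannian setting \cite{AGS,BGL,DS}; Section \ref{sec:3} is a nonlinear variant. The dependence of our resolvent on time follows the Li--Yau method. The density bound in Appendix \ref{app:B} is Rajala's argument \cite{Ra}, first used in Lorentzian signature by Braun \cite{Br}.

\section{Preliminaries}

\subsection{Distributional Ricci curvature}

In a chart,
\begin{equation}\label{eq:Rij}
R_{ij}=\partial_k\Gamma^k_{ij}-\partial_i\partial_j\log\sqrt{|\det g|}+\Gamma^k_{kl}\Gamma^l_{ij}-\Gamma^k_{il}\Gamma^l_{kj}\ \in\ W^{-1,2}_{\loc}+L^1_{\loc}.
\end{equation}
It acts on compactly supported functions in $C^0\cap W^{1,2}$. The action is continuous along sequences that converge uniformly, are bounded in $W^{1,2}$ and have supports in a fixed compact set. By approximation, $R_{ij}$ transforms as a tensor.

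Suppose that $R_{ij}v^iv^j\ge k(\cdot,v)$ for each constant vector $v$, wherever $v$ is future time-like. By polarization the $R_{ij}$ are measures. Taking densities with respect to a dominating measure and letting $v$ run through a countable dense set, we get $R_{ij}X^iX^j\ge k(X)$ for every continuous $X$ with values in $\Int(\cC)$. So it suffices to check $\Ric\ge k$ on constant vectors, and the bound then applies to continuous fields.

\subsection{The local model}

Fix $p$ and let $1/p+1/q=1$. The Lagrangian $\cL_p$ is convex in $v$, with positive definite Hessian on $\Int(\cC)$ \cite[Lemma 2.1]{MS}. On the open cone $\partial_v\cL_p(\Int(\cC))$ its Legendre transform is $\cH_p(x,\xi)=-\frac1q(-g^{-1}(\xi,\xi))^{q/2}$.

Fix $v_0\in\Int(\cC)$ and a chart centred at its base point. Put $\xi_0:=\partial_v\cL_p(v_0)$, and let $P$ be the second order Taylor polynomial of $\xi\mapsto\cH_p(0,\xi_0+\xi)$ at $0$. Take cut-off functions $\zeta_1,\zeta_2$ equal to $1$ on $B_1$ and $B_4$ respectively. For small $\eta,\varrho>0$ set $U:=B_\varrho(0)$ and
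\[
\hat g:=g(0)+\zeta_1(x/\varrho)\,(g-g(0)),\qquad
\hat H:=P+\zeta_2(\xi/\eta)\big(\cH_p^{\hat g}(x,\xi_0+\xi)-P\big).
\]
We extend both $\Z^n$-periodically in $x$.

Choosing first $\eta$ and then $\varrho$ small, we have $c\le\hat H_{\xi\xi}\le C$. Moreover $\hat H$ is a smooth function of $(\hat g(x),\xi)$ and does not depend on $x$ for large $\xi$. Its Legendre transform $\hat L$ satisfies $c\le\hat L_{vv}\le C$, and $\hat L,\hat L_v$ are $\alpha$-H\"older in $x$, uniformly in $v$. Finally
\[
\hat L=\cL_p-\xi_0\cdot v\qquad\text{on }E:=\{(x,\hat H_\xi(x,\xi)):x\in U,\ |\xi|<4\eta\}.
\]
The set $E$ is a neighbourhood of $v_0$ that can be made arbitrarily small. We denote by $\hat\cA$ the action of $\hat L$, and by $\hat c_h(x,y)$ its minimum over curves from $x$ to $y$ in time $h$. The \emph{chord velocity} of a curve over $[a,b]$ is $(\gamma_b-\gamma_a)/(b-a)$. We set $\beta:=\alpha/4$.

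\begin{lemma}\label{lem:min}
{\rm(a)} A minimizer of $\hat\cA$ on an interval of length at most $1$, with chord velocity bounded by $R$, satisfies $|\dot\gamma_t-\dot\gamma_{t'}|\le C_R|t-t'|^\beta$.

{\rm(b)} There is $\eta_1>0$ such that, whenever
\begin{equation}\label{eq:narrow}
|x|\le\eta_1,\qquad h\le\eta_1,\qquad |(y-x)/h-v_0|\le\eta_1,
\end{equation}
the minimizers of $\cA$ in $M$ from $x$ to $y$ in time $h$ are exactly those of $\hat\cA$, and $\min\cA=\hat c_h(x,y)+\xi_0\cdot(y-x)$.
\end{lemma}

\begin{proof}
(a) Comparison with the chord bounds $\|\dot\gamma\|_{L^2}$. Hence $\operatorname{diam}\gamma(J)\le C|J|^{1/2}$ for every subinterval $J$. Now compare with the chord over $J$, of velocity $\bar v_J$, and freeze $x$. Uniform convexity gives $\fint_J|\dot\gamma-\bar v_J|^2\le C|J|^{\alpha/2}$, and Campanato's criterion applies.

(b) By (a) there is a ball $W$ around $v_0$ such that, near the origin, $\bar W$ lies in $E$ and so do the velocities of short $\hat\cA$-minimizers with chord velocity in $W$. Let $\cA'$ be the action of $\cL_p-\xi_0\cdot v$. It agrees with $\hat\cA$ on these minimizers. It therefore suffices to show that any $\gamma$ from $x$ to $y$ with $\cA'(\gamma)\le\hat c_h(x,y)$ minimizes $\hat\cA$ and satisfies equality.

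Such a $\gamma$ is causal, so it stays near the origin by strong causality. There, some linear function increases at a uniform rate along causal curves. Hence the diameter of any arc of $\gamma$ is at most $C$ times the distance between its ends.

Call a dyadic interval $J=[a,b]$ \emph{active} if the inequality $\cA'(\gamma|_J)\le\hat c_{|J|}(\gamma_a,\gamma_b)$ holds for $J$ and for all its dyadic ancestors. Let $J$ be active with chord velocity $\bar v\in W$. Let $L^+$ be the Lagrangian of the constant metric $g(\gamma_a)-C|J|^\alpha\,\mathrm{Id}$, with $C$ so large that $\cL_p\ge L^+$ over $\gamma(J)$. Using the chord to bound $\hat c$, and Jensen's inequality, the chord velocities $v',v''$ of the two halves of $J$ satisfy
\[
\tfrac12L^+(v')+\tfrac12L^+(v'')\le|J|^{-1}\cA(\gamma|_J)\le L^+(\bar v)+C|J|^\alpha .
\]
Since $\bar v=(v'+v'')/2$ and $L^+$ is convex, uniformly so near $\bar v$, we get $|v'-\bar v|=|v''-\bar v|\le C|J|^{\alpha/2}$. These increments are summable. So for small $\eta_1$ all active intervals and their halves have chord velocity in $W$.

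On each maximal non-active dyadic interval, replace $\gamma$ by a minimizer of $\hat\cA$. Each replacement strictly lowers $\cA'$. Outside these intervals $\dot\gamma\in\bar W$ a.e. The new curve $\gamma'$ thus has velocities in $E$, and
\[
\hat c_h(x,y)\le\hat\cA(\gamma')=\cA'(\gamma')\le\cA'(\gamma)\le\hat c_h(x,y).
\]
Hence nothing was replaced, and $\gamma$ minimizes $\hat\cA$.
\end{proof}

An optimal plan on $[0,h]$ is \emph{narrow} if \eqref{eq:narrow} holds on $\supp\mu_0\times\supp\mu_h$. We will decrease $\eta_1$ finitely many times. A \emph{subplan} is a normalized restriction of a plan to a Borel set of curves, possibly on a subinterval of time. Subplans of optimal plans are optimal, since a better competitor could be glued back in.

\section{Evolution and regularization of Kantorovich potentials}\label{sec:3}

In this section we work in a local model. Functions are periodic unless stated otherwise, $\mm:=\vol_{\hat g}=\theta\,dx$, and divergences refer to $\mm$. We write
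\[
\Box u:=\dv\hat H_\xi(x,du).
\]
A \emph{subsolution} is a Lipschitz function $u_t(x)$ with $\partial_tu+\hat H(x,du)\le0$ a.e. By mollification, it satisfies $u_{t'}(\gamma_{t'})-u_t(\gamma_t)\le\hat\cA(\gamma|_{[t,t']})$ along every curve. A curve is \emph{calibrated} by $u$ if equality holds.

\begin{lemma}\label{lem:HL}
{\rm(a)} If $\Lip a\le3\eta$ and $h\le1$, then $u_t(y):=\min_x\{a(x)+\hat c_t(x,y)\}$ is Lipschitz for $t\in[0,h]$, solves $\partial_tu+\hat H(x,du)=0$ a.e., and has $\Lip u_t\le\Lip a+Ch^\beta$. The same holds for the backward evolution $\max_y\{a(y)-\hat c_{h-t}(x,y)\}$.

{\rm(b)} For small $\eta_1$, every narrow plan is concentrated on curves calibrated by a subsolution with $\Lip u_t\le2\eta$.
\end{lemma}

\begin{proof}
(a) A curve $\gamma$ realizing $u_t(y)$ has bounded chord velocity, so Lemma \ref{lem:min}(a) applies. Vary it to $\gamma_\tau+\varepsilon(\delta-\tau)_+z$ with $|z|=1$. The action changes by $-\varepsilon\delta\,\hat L_v(\gamma_0,\dot\gamma_0)\cdot z+O(\varepsilon^2\delta)+o(\delta)$. Letting $\delta\to0$ and then $\varepsilon\to0$ gives $|\hat L_v(\gamma_0,\dot\gamma_0)|\le\Lip a$. It also gives $\hat L_v(\gamma_0,\dot\gamma_0)=da(\gamma_0)$ if $a$ is differentiable there.

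The Lipschitz continuity of $u$ and the equation follow from dynamic programming in the usual way. The same variation at the other end gives $du_t(y)=\hat L_v(\gamma_t,\dot\gamma_t)$ a.e. Lemma \ref{lem:min}(a) now yields the bound.

(b) Let $c^\eta(x,y):=\min_{x'}\{\hat c_h(x',y)+\eta\operatorname{dist}(x',x+\Z^n)\}$. We claim that $c^\eta=\hat c_h$ under \eqref{eq:narrow}. A minimum point $x'$ is within $C\eta_1$ of $x$. Suppose $x'\neq x$ and put $z:=(x'-x)/|x'-x|$. By the proof of (a), the minimizer from $x'$ to $y$ has initial velocity $\hat H_\xi(x',\eta z)$. Its chord velocity $w$ therefore satisfies $z\cdot(w-v_0)\ge c\eta-C\eta_1^\beta$. But $w=(y-x)/h-|x'-x|z/h$ gives $z\cdot(w-v_0)\le\eta_1$. This is impossible for small $\eta_1$.

By Lemma \ref{lem:min}(b), the end coupling of a narrow plan is optimal for the continuous cost $\hat c_h$. Kantorovich duality \cite[Theorem 5.10]{Vil} gives continuous $a_0,a_1$ on the two supports with $a_1(y)-a_0(x)\le\hat c_h(x,y)$, and equality a.s. The function
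\[
a(x):=\max_{y\in\supp\mu_h}\{a_1(y)-c^\eta(x,y)\}
\]
is $\eta$-Lipschitz. It satisfies $a\le a_0$ on $\supp\mu_0$, and $a_1(y)-a(x)\le\hat c_h(x,y)$ for all $x$. Its evolution from (a) calibrates the plan.
\end{proof}

We need one linear estimate.

\begin{lemma}\label{lem:lin}
Let $A$ be measurable and symmetric with $c\le A\le C$, and let $0<s\le\delta^2$. If $w\in W^{1,2}(B_{2\delta}(x))$ satisfies $w-s\dv(A\,dw)\le s\dv Z$ weakly, then
\[
w\le C\sqrt s\,\|Z\|_\infty+Cs^{-n/4}e^{-c\delta/\sqrt s}\|w_+\|_{L^2(B_{2\delta}(x))}\qquad\text{on }B_{\sqrt s/2}(x).
\]
If the inequality holds on $\R^n$ and $w$ is periodic or bounded, the last term can be omitted.
\end{lemma}

\begin{proof}
Test with $w_+\omega^2$, where $\omega=\zeta e^{-c|\cdot-x|/\sqrt s}$ and $\zeta$ is a cut-off equal to $1$ on $B_\delta(x)$. This gives
\[
\int w_+^2\omega^2\le Cs\int w_+^2|d\omega|^2+Cs\int|Z|^2\omega^2 .
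\]
For small $c$ the part of $d\omega$ coming from the exponential is absorbed. Hence
\[
\int w_+^2\omega^2\le Cs^{1+n/2}\|Z\|^2_\infty+Ce^{-2c\delta/\sqrt s}\|w_+\|_{L^2}^2 .
\]
Conclude with the local boundedness of subsolutions on $B_{\sqrt s}(x)$ \cite[Theorem 8.17]{GiTr}. For the last claim let $\delta\to\infty$.
\end{proof}

For $s>0$ let $J_sf$ be the minimizer of
\[
u\mapsto\int_{\R^n/\Z^n}\Big[\frac{(u-f)^2}{2s}+\hat H(x,du)\Big]d\mm .
\]
It is the unique periodic weak solution of $J_sf-s\Box J_sf=f$. We set $J_0f:=f$.

\begin{lemma}\label{lem:res}
Let $\Lip f\le3\eta$ and $0<s\le1$.
\begin{enumerate}
\item[(a)] $J_sf\in C^1\cap W^{2,2}$ and $|J_sf-f|\le C\sqrt s$. As $s\to0$, $dJ_sf\to df$ in $L^2$, and $\Lip J_sf\le\Lip f+o(1)$ uniformly in $f$.
\item[(b)] $|J_s(f_1+f_2)-J_sf_1-f_2|\le C\sqrt s\,\Lip f_2$ for all Lipschitz $f_1,f_2$.
\item[(c)] If $\Box f$ is Lipschitz, then $\Box J_sf\to\Box f$ uniformly as $s\to0$.
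\end{enumerate}
\end{lemma}

\begin{proof}
For any two functions, $\Box u-\Box u'=\dv(A\,d(u-u'))$, where $A$ is an average of $\hat H_{\xi\xi}$. Thus $w=J_sf-f$ solves $w-s\dv(A\,dw)=s\dv\hat H_\xi(x,df)$. Likewise, the function $w$ estimated in (b) solves $w-s\dv(A\,dw)=s\dv(A\,df_2)$. Lemma \ref{lem:lin} gives the bound on $J_sf-f$, and (b). Part (c) follows from (b), because $J_s(f-s\Box f)=f$.

Minimality gives $\int\hat H(x,dJ_sf)\,d\mm\le\int\hat H(x,df)\,d\mm$. Together with $J_sf\to f$ and uniform convexity, this gives $dJ_sf\to df$ in $L^2$.

We now use the following interior estimate \cite{GG}. Suppose $c\le a_\xi\le C$, $|a(x,0)|\le C$ and $|a(x,\xi)-a(x',\xi)|\le C(1+|\xi|)|x-x'|^\alpha$. Then a bounded weak solution of $\partial_ia^i(x,du)=b\in L^\infty$ in $B_2$ is bounded in some $C^{1,\alpha'}(B_1)$, in terms of these constants, $\|b\|_\infty$ and $\|u\|_\infty$.

It applies, with uniform constants on balls of unit radius, to
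\[
\tilde u(y):=s^{-1/2}\big(J_sf(x+\sqrt s\,y)-f(x)\big).
\]
So $J_sf\in C^1$. Difference quotients then give $J_sf\in W^{2,2}$, since the coefficients have $x$-derivatives in $L^2$.

Finally take any sequences $s_j\to0$, $x_j\to\bar x$, and $f_j$ with $\Lip f_j\to\ell$. A subsequence of the $\tilde u_j$ converges in $C^1_{\loc}$ to a solution of
\[
\tilde u-\partial_i\hat H_{\xi_i}(\bar x,d\tilde u)=\tilde f\quad\text{on }\R^n,\qquad\Lip\tilde f\le\ell,\quad\tilde u-\tilde f\in L^\infty .
\]
This equation has constant coefficients. So Lemma \ref{lem:lin}, with $Z=0$, applies to $\tilde u(\cdot+z)-\tilde u-\ell|z|$ and gives $\Lip\tilde u\le\ell$. Hence $\limsup|dJ_{s_j}f_j(x_j)|\le\ell$, which is the remaining claim.
\end{proof}

The next proposition is the substitute for the Riccati inequality.

\begin{proposition}\label{prop:ric}
Assume $\Ric\ge k$, and let $\kappa$ be a constant with $\kappa\le k$ on $E$. Let $u$ be a subsolution on $[t,t']$ with $\Lip u_\tau\le3\eta$. Let $m\in C^1([t,t'])$ be positive on $(t,t')$, and put $u^s_\tau:=J_{sm(\tau)^2}u_\tau$. Then for small $s$ and every curve $\gamma$ in $\frac12U$ calibrated by $u$,
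\begin{equation}\label{eq:ric}
\Big[\frac{u^s_\tau-u_\tau}{s}(\gamma_\tau)\Big]_{\tau=t}^{\tau=t'}\le\int_t^{t'}(n\,m'^2-\kappa m^2)\,d\tau+Cs,
\end{equation}
with $C$ independent of $s$ and $\gamma$.
\end{proposition}

\begin{proof}
Put $a:=m^2$, $X:=\hat H_\xi(x,du^s)$, $F:=\Box u^s=(u^s-u)/(sa)$, and
\[
\mathsf Lw:=\dv(\hat H_{\xi\xi}(x,du^s)\,dw).
\]
Subtracting the equations at two times and testing with the difference, we see that $\tau\mapsto u^s_\tau$ is locally Lipschitz from $(t,t')$ into $W^{1,2}$. It is therefore differentiable at a.e.\ $\tau$, and
\begin{equation}\label{eq:dt}
\partial_\tau u^s-sa\,\mathsf L\partial_\tau u^s=\partial_\tau u+sa'F .
\end{equation}
Since $|sa'F|\le C\sqrt s$, Lemma \ref{lem:lin} bounds $\partial_\tau u^s$ uniformly. So $u^s$ is Lipschitz.

For small $s$ we have $|du^s|<4\eta$ by Lemma \ref{lem:res}. Thus $X$ takes values in $E$ over $U$. We apply Lemma \ref{lem:boch} to $\xi_0\cdot x+u^s$. With $\mathsf h:=\hat H(x,du^s)$, it gives $\mathsf L\mathsf h\ge dF(X)+F^2/n+\kappa$ weakly in $U$. By the convexity of $\hat H$,
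\[
\mathsf h-sa\,dF(X)=\hat H(x,du^s)+\hat H_\xi(x,du^s)\cdot(du-du^s)\le\hat H(x,du).
\]
Hence $\mathsf h-sa\,\mathsf L\mathsf h\le\hat H(x,du)-sa(F^2/n+\kappa)$. Add \eqref{eq:dt} and use that $u$ is a subsolution. The function $w:=\partial_\tau u^s+\mathsf h$ then satisfies, in $U$,
\[
w-sa\,\mathsf Lw\le s\Big(a'F-\frac{aF^2}{n}-\kappa a\Big)\le s(n\,m'^2-\kappa m^2).
\]
The right-hand side is constant in $x$, and $w$ is bounded. By Lemma \ref{lem:lin},
\[
w\le s(n\,m'^2-\kappa m^2)+Cs^2\qquad\text{a.e.\ in }\tfrac34U .
\]
Integrate this Hamilton--Jacobi inequality along $\gamma$, and subtract the identity $\hat\cA(\gamma)=[u_\tau(\gamma_\tau)]_t^{t'}$.
\end{proof}

\section{Optimal transport formulation of the Einstein equations}

\subsection{From lower Ricci bounds to convexity}

We begin with narrow plans. We use the duality formula
\[
\Ent(\mu)=\sup_f\Big\{\int f\,d\mu-\log\int e^fd\mm\Big\},
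\]
where $f$ runs over the smooth functions on $\R^n/\Z^n$.

\begin{proposition}\label{prop:narrow}
Assume $\Ric\ge k$ and $\kappa\le k$ on $E$. Let $\Pi$ be a narrow plan on $[0,h]$ such that $\mu_0$ has bounded density.
\begin{enumerate}
\item[(a)] $\mu_t$ has bounded density for every $t<h$.
\item[(b)] If $\mu_h$ has bounded density too, then $e$ is continuous on $[0,h]$ and
\begin{equation}\label{eq:lin}
e''+2\omega e'+n\omega^2\ge\kappa\qquad\text{for every }\omega\in\R .
\end{equation}
Moreover, for each $t$, the curve $\gamma$ is a.s.\ a function of $\gamma_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u$ be given by Lemma \ref{lem:HL}(b). All curves below have bounded speed, so they stay in $\frac12U$ if $\eta_1$ is small. Fix $t\in(0,h)$ and put $\ell_s(t):=\int\Box J_su_t\,d\mu_t$. The main point is the inequality
\begin{equation}\label{eq:tan}
\int f\,d\mu_t-\log\int e^fd\mm+t\limsup_{s\to0}\ell_s(t)\le e(0)-\frac{\kappa t^2}{2}
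\end{equation}
for all smooth $f$.

\textbf{Step 1}: an auxiliary plan.
For small $s$ put
\[
\sigma:=s/t,\qquad\psi:=J_s(u_t+\sigma f),\qquad F:=\Box\psi .
\]
The function $F$ is Lipschitz. Let $b_\tau$, $\tau\in[0,t]$, be the backward evolution with $b_t=\psi$. Lemmas \ref{lem:HL} and \ref{lem:res} give $\Lip b_\tau\le3\eta$. We claim that there is a plan $\Pi'$, calibrated by $b$ and starting from $\mu_0$, whose final marginal $\nu$ satisfies
\begin{equation}\label{eq:aux}
\Ent(\nu)\le e(0)-t\int F\,d\nu-\frac{\kappa t^2}{2}.
\end{equation}

Let $F_\tau(x)$ be the maximum of $F(\gamma_t)$ over the curves on $[\tau,t]$ that start at $x$ and are calibrated by $b$. This function is bounded and upper semicontinuous. Put $Y^\delta_\tau:=\hat H_\xi(x,dJ_\delta b_\tau)$. Proposition \ref{prop:ric} with $m=1$, and Lemma \ref{lem:res}(c), give
\begin{equation}\label{eq:div}
\dv Y^\delta_\tau\ge F_\tau+\kappa(t-\tau)-o(1)\qquad\text{as }\delta\to0,
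\end{equation}
uniformly in $\tau$ and in $x$ near the origin.

Both $Y^\delta$ and $\dv Y^\delta$ are continuous. Mollify in $x$, replacing $\theta$ by $\theta_\varepsilon$ and $Y^\delta$ by $\tilde Y^\delta:=(\theta Y^\delta)_\varepsilon/\theta_\varepsilon$. For $\varepsilon=\varepsilon(\delta)$ small, $\tilde Y^\delta$ and its divergence with respect to $\theta_\varepsilon dx$ are uniformly within $\delta$ of $Y^\delta$ and $\dv Y^\delta$, and $|\theta_\varepsilon-\theta|\le\delta$.

Let $\Pi^\delta$ be the plan obtained by flowing $\mu_0$ along $\tilde Y^\delta$, with marginals $\nu^\delta_\tau$. By Liouville's formula and \eqref{eq:div}, their densities are bounded independently of $\delta$, and
\[
\Ent(\nu^\delta_t)\le e(0)-\int_0^t\!\!\int F_\tau\,d\nu^\delta_\tau\,d\tau-\frac{\kappa t^2}2+o(1).
\]
Since $b$ solves the Hamilton--Jacobi equation a.e., Lemma \ref{lem:res}(a) gives
\begin{align*}
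\int\big[\hat\cA(\gamma)-b_t(\gamma_t)+b_0(\gamma_0)\big]d\Pi^\delta
&=\int_0^t\!\!\int\big[\hat L(x,\tilde Y^\delta)+\hat H(x,db)-db\cdot\tilde Y^\delta\big]d\nu^\delta_\tau\,d\tau\\
&\le C\|\tilde Y^\delta-\hat H_\xi(x,db)\|^2_{L^2}\longrightarrow0 .
\end{align*}
The curves are equi-Lipschitz, so $\Pi^\delta$ has a weak limit point $\Pi'$. It is calibrated by $b$, because the action is lower semicontinuous. The densities converge weakly-$*$ in $L^\infty$, so the term with $F_\tau$ passes to the limit. Finally $F_\tau(\gamma_\tau)\ge F(\gamma_t)$ for $\Pi'$-a.e.\ $\gamma$. This proves \eqref{eq:aux}.

\textbf{Step 2}: proof of \eqref{eq:tan}.
Both $u$ and $b$ are subsolutions, $\Pi'$ is calibrated by $b$, and $\Pi$ is calibrated by $u$. Therefore
\[
\int(\psi-u_t)\,d\nu\ \ge\ \int(b_0-u_0)\,d\mu_0\ \ge\ \int(\psi-u_t)\,d\mu_t .
\]
The equation for $\psi$ reads $\psi-u_t=\sigma(tF+f)$. With \eqref{eq:aux} we obtain
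\begin{align*}
\int(tF+f)\,d\mu_t&\le e(0)-\frac{\kappa t^2}2+\int f\,d\nu-\Ent(\nu)\\
&\le e(0)-\frac{\kappa t^2}2+\log\int e^fd\mm .
\end{align*}
By Lemma \ref{lem:res}(b), $tF+f=t\,\Box J_su_t+f+O(\sqrt s)$. Letting $s\to0$ gives \eqref{eq:tan}.

\textbf{Step 3}: proof of (a).
Use Proposition \ref{prop:ric} on $[t,h]$ with $m(\tau)=(h-\tau)/(h-t)$. It gives
\[
\liminf_{s\to0}\ell_s(t)\ge-\frac n{h-t}-|\kappa|h .
\]
So \eqref{eq:tan} yields $e(t)\le e(0)+C_t$, with $C_t$ independent of the plan. In particular $\mu_t=\rho_t\mm$. Applied to the subplan $\{\rho_t(\gamma_t)>e^{C_t}\|\rho_0\|_\infty\}$, this inequality would be false. That set is therefore negligible.

\textbf{Step 4}: proof of (b).
All $\mu_t$ now have bounded densities. Hence \eqref{eq:tan} holds with any $t_0<t$ in place of $0$. Reversing time, which replaces $\hat H(x,\xi)$ by $\hat H(x,-\xi)$ and $u$ by $-u$, gives the corresponding inequality for $t_0>t$. Consequently every limit point $\ell$ of $\ell_s(t)$ is finite, and
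\[
e(t_0)\ge e(t)-(t_0-t)\,\ell+\frac\kappa2(t_0-t)^2\qquad\text{for all }t_0\in[0,h].
\]
So $e-\kappa t^2/2$ is convex. Being lower semicontinuous, it is continuous on $[0,h]$. Wherever $e$ is differentiable,
\begin{equation}\label{eq:der}
e'(t)=-\lim_{s\to0}\int\Box J_su_t\,d\mu_t .
\end{equation}
Integrate \eqref{eq:ric} against $\Pi$ and let $s\to0$. This gives $(m^2e')'\ge\kappa m^2-n\,m'^2$, and $m=e^{\omega t}$ gives \eqref{eq:lin}.

Finally split $\Pi=\Pi^1+\Pi^2$ along a Borel set of curves, and put $e^i(t):=\int\rho^i_t\log\rho^i_t\,d\mm$ for the unnormalized densities. The same $u$ calibrates all three plans, and the right-hand side of \eqref{eq:der} is linear in the plan. So $e-e^1-e^2$ is constant on $[0,h]$. It vanishes at time $t$ if and only if $\mu^1_t\perp\mu^2_t$.

Thus any event of the form $\{\gamma_{t'}\in A\}$ agrees a.s.\ with an event depending only on $\gamma_t$. Countably many such events separate curves, which proves the last claim.
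\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}, $(1)\Rightarrow(2)$ and the last assertion]
Let $\Pi$ be regular with bounded ends, say on $[0,1]$, and let $\mathcal K$ be its support in $C^1$. Fix $\varepsilon>0$. The velocities of the curves in $\mathcal K$ form a compact subset of $\Int(\cC)$. Cover it by the sets $\{|x|,|v-v_0|<\eta_1/2\}$ of finitely many local models, on each of which $k$ oscillates by less than $\varepsilon$.

The velocities are equicontinuous, so the following holds for all small $h$. A subplan is narrow, for one of these models, on a window of length $h$ as soon as its positions and velocities at one time of the window are sufficiently close together.

Partition $\mathcal K$ into finitely many Borel pieces of such small $C^1$-diameter. Each piece is narrow on every window of length $h$. Repeated use of Proposition \ref{prop:narrow}(a) shows that every $\mu_t$ has bounded density.

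Next, two curves of $\mathcal K$ that meet at a time $t\in(0,1)$ have the same velocity there. Suppose the velocities were $w\ne w'$. Exchange the tails of the two curves and join the pieces by straight segments over $[t-\delta,t+\delta]$. The sum of the two actions changes by
\[
2\delta\big[2\cL_p(\tfrac{w+w'}2)-\cL_p(w)-\cL_p(w')+o(1)\big]<0 .
\]
For fixed small $\delta$ the gain persists for nearby curves, which contradicts optimality.

By compactness, $\dot\gamma_t$ is then a uniformly continuous function of $(t,\gamma_t)$ for $t$ in compact subsets of $(0,1)$. So a fine partition according to $\gamma_t$ alone produces subplans that are narrow on a window around $t$, whose length is locally uniform in $t$. By Proposition \ref{prop:narrow}(b), $\gamma_t$ a.s.\ determines $\gamma$ on this window. Chaining windows, it determines all of $\gamma$.

Return to the first partition, and let $e^i$ be the unnormalized entropies of its pieces. By what we just proved, $e=\sum e^i$ on $(0,1)$. Summing \eqref{eq:lin} and letting $\varepsilon\to0$ gives
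\begin{equation}\label{eq:linglob}
e''+2\omega e'+n\omega^2\ge\int k(\dot\gamma_t)\,d\Pi\qquad\text{for every }\omega\in\R .
\end{equation}
Optimizing in $\omega$ gives \eqref{eq:CD}.

At the endpoint $0$ we have $\sum e^i(0)\le e(0)\le\liminf_{t\downarrow0}e(t)=\sum e^i(0)$. Hence $e$ is continuous there, and the pieces are mutually singular at time $0$. This holds for every finer partition, so $\gamma_0$ also determines $\gamma$. The endpoint $1$ is treated in the same way.
\end{proof}

\subsection{From convexity to lower Ricci bounds}\label{sec:test}

Fix a test datum, let $R:=|v|+\lambda+1$, and let $x$ range in a compact subset of $O$. Since $|\Gamma_r|\le Cr^{\alpha-1}$, for small $r$ the map $\Psi=\Psi_{x,r}$ is a diffeomorphism on $B_R$. Its differential is $rD$, with $D=\mathrm{Id}-r\Gamma_r(x)(y,\cdot)=\mathrm{Id}+O(r^\alpha)$. Put
\[
G:=r^{-2}\Psi^*g,\qquad \epsilon^2=\epsilon_r(x)^2:=\int_{B_R}|\partial G|^2dy .
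\]
Then $G=g(x)+O(r^\alpha)$ on $B_R$. We describe curves by $y_t:=\Psi^{-1}(\gamma_{rt})$, $t\in[-1,1]$. Their $G$-action is $\cA(\gamma)/r$.

\begin{lemma}\label{lem:test}
For small $r$, test plans exist, are regular, and form a compact convex set. On their supports $\sup_t|\dot y_t-v|\to0$ as $r\to0$, uniformly in $x$.
\end{lemma}

\begin{proof}
The chords from $B^-$ to $B^+$ have velocities in a compact subset of $\Int(\cC)$. Apply Lemma \ref{lem:min} in finitely many models. The cost is continuous, and the minimizers form a $C^1$-compact set of time-like curves whose velocities are within $Cr^\beta$ of their chord velocities. The first assertions follow.

Let $r_j\to0$ and $x_j\to x$. The rescaled costs converge uniformly to $2L((y'-y)/2)$, where $L$ is the Lagrangian of the constant metric $g(x)$. The end marginals converge to the uniform measures on $B_\lambda(\mp v)$. By Jensen's inequality the only optimal coupling in the limit is the translation by $2v$, so the couplings converge to it.

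Let $(y,y+2v+z)$ be a limit of points of their supports. The pair $(y+z/2,\,y+z/2+2v)$ is also such a limit, because balls are convex. Cyclical monotonicity gives
\[
L(v+z/2)+L(v)\le2L(v+z/4).
\]
By strict convexity, $z=0$.
\end{proof}

\begin{lemma}\label{lem:avg}
As $r\to0$, we have $r^{-2}\epsilon_r^2\to0$ in $L^1_{\loc}(O)$. For $\zeta\in C_c^\infty(B_R)$,
\[
r^{-2}\langle\Ric_G(v,v),\zeta\rangle\longrightarrow R_{ij}v^iv^j\int\zeta\,dy\qquad\text{in }\mathcal D'(O).
\]
The second limit holds in $L^1_{\loc}$ if $R_{ij}\in L^1_{\loc}$. Both are locally uniform if $g\in C^1$ and $R_{ij}$ is continuous.
\end{lemma}

\begin{proof}
The Christoffel symbols of $G$ are $rD^{-1}[\Gamma(\Psi)(D\cdot,D\cdot)-\Gamma_r(x)]$. Hence
\[
r^{-2}\epsilon_r(x)^2\le C\fint_{B_{2Rr}(x)}\big(|\Gamma-\Gamma_r(x)|^2+r^{2\alpha}|\Gamma|^2\big).
\]
This tends to $0$ in $L^1_{\loc}$, since $\Gamma_r\to\Gamma$ in $L^2_{\loc}$ and translations are continuous in $L^2$. For $g\in C^1$ it tends to $0$ locally uniformly.

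By tensoriality, $r^{-2}\langle\Ric_G(v,v),\zeta\rangle=\langle R_{ij},Z^{ij}_{x,r}\rangle$, where
\[
Z^{ij}_{x,r}(z)=r^{-n}Z^{ij}\big(\tfrac{z-x}r,\ r\Gamma_r(x)\big).
\]
Here $Z^{ij}$ is smooth, compactly supported in its first argument, and $Z^{ij}(\cdot,0)=\zeta v^iv^j$. So $Z^{ij}_{x,r}$ differs from the kernel $r^{-n}\zeta(\frac{z-x}r)v^iv^j$ by at most $Cr^{\alpha-n}$. The gradient of the difference is at most $Cr^{-n}|\Gamma_r(x)|$, and its support lies in $B_{Cr}(x)$.

For $\varphi\in C^\infty_c(O)$, the functions $\int\varphi(x)Z^{ij}_{x,r}\,dx$ therefore converge uniformly to $\varphi\,v^iv^j\int\zeta$. They are bounded in $W^{1,2}$, because $\Gamma_r$ is bounded in $L^2_{\loc}$. This gives the limit in $\mathcal D'$. The two stronger statements are the usual properties of approximate identities.
\end{proof}

We now normalize. Let $\theta$ be $\sqrt{|\det G|}$ divided by its mean over $B_R$. Put $V_\pm:=\int_{B_\lambda(\pm v)}\theta\,dy$ and $\delta:=\frac12\log(V_-/V_+)$. By Poincar\'e's inequality,
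\[
\|\theta-1\|_{L^2}+|\delta|\le C\epsilon,\qquad\text{while}\qquad\|\theta-1\|_\infty+|\delta|\le Cr^\alpha .
\]
Multiply the test plan by $\sqrt{V_+V_-}$, and let $\rho_t$ be the density of the law of $y_t$ with respect to $\theta\,dy$. Then $\rho_{\pm1}=e^{\pm\delta}$ on $B_\lambda(\pm v)$. For a constant $\kappa$ consider the condition
\begin{equation}\label{eq:D}
\rho_t\le\bar\rho_t:=\exp\big(t\delta-\tfrac12\kappa r^2(1-t^2)\big)\qquad\text{for all }t\in[-1,1].
\end{equation}

If the entropy is $k$-convex and $k(x,v)>\kappa$ on the compact set under consideration, then \eqref{eq:D} holds for small $r$. Indeed, by Lemma \ref{lem:test} every subplan has $e''\ge\kappa r^2$ in the rescaled time. The subplan $\{\rho_t(y_t)>\bar\rho_t\}$ would violate this inequality.

\begin{proposition}\label{prop:exp}
Let a test plan satisfy \eqref{eq:D}, and let $0\le\chi\in C_c^\infty(B_\lambda)$. Put $\chi_t:=\chi(\cdot-tv)$ and
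\[
\Delta(t):=\int\chi_t(\bar\rho_t-\rho_t)\,\theta\,dy\ \ge0,\qquad S(t):=\langle\Ric_G(v,v)-\kappa r^2,\chi_t\rangle .
\]
Then $\Delta(\pm1)=0$, $\Delta\in W^{2,1}(-1,1)$, and for every $Q\ge1$
\begin{equation}\label{eq:exp}
\int_{-1}^1|\Delta''+S|\,dt\le\frac1Q\int_{-1}^1\Delta\,dt+CQ(\epsilon^2+r^4),
\end{equation}
with $C$ independent of $x$, $r$ and $Q$.
\end{proposition}

\begin{proof}
Here $L$ and $\Gamma$ denote the Lagrangian and the Christoffel symbols of $G$.

\textbf{Step 1}: the velocities are close to $v$. We claim that
\begin{equation}\label{eq:vel}
\mathcal E(\Pi)^2:=\int\!\!\int_{-1}^1|\dot y_t-v|^2dt\,d\Pi\le C\epsilon^2 .
\end{equation}
Translate the two end densities to the ball $B_\lambda$. They are bounded below, have equal mass, and differ by $O(\epsilon)$ in $L^2$. Solving the Neumann problem for their difference and using the Benamou--Brenier formula, we see that their Euclidean $W_2$ distance is $O(\epsilon)$. So the Euclidean displacement interpolation $\Pi'$ between the ends has $\mathcal E(\Pi')\le C\epsilon$. It has bounded densities, since this interpolation preserves upper bounds on densities \cite[Chapter 17]{Vil}.

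Let $\bar G$ be the mean of $G$, let $\bar\xi$ be the momentum of $v$ for $\bar G$, and put $\ell(y):=L(y,v)$. For the velocities $w$ occurring in $\Pi$ and $\Pi'$,
\[
L(y,w)=\ell(y)+\bar\xi\cdot(w-v)+O(|G-\bar G|\,|w-v|)+N(y,w),
\]
where $c|w-v|^2\le N\le C|w-v|^2$. By the pointwise characterization of Sobolev functions \cite{Ha}, there is $\mathsf M$ with $\|\mathsf M\|_{L^2}\le C\|d\ell\|_{L^2}\le C\epsilon$ such that, off a null set,
\[
|\ell(y)-\ell(y')|\le|y-y'|\,(\mathsf M(y)+\mathsf M(y')).
\]
Apply this to $y_t$ and $y_{-1}+(t+1)v$, whose laws have bounded densities. For both $\tilde\Pi=\Pi$ and $\tilde\Pi=\Pi'$, the total action equals
\[
A_0+\iint N\,dt\,d\tilde\Pi+O\big(\epsilon\,\mathcal E(\tilde\Pi)\big),
\]
where $A_0$ depends only on the end marginals. Optimality of $\Pi$ gives $c\,\mathcal E(\Pi)^2\le C\epsilon\,\mathcal E(\Pi)+C\epsilon^2$, which is \eqref{eq:vel}.

\textbf{Step 2}: the geodesic equation.
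Let $\mathcal S$ be a Borel set of curves and $\zeta\in C_c^\infty((-1,1),\R^n)$. The integral over $\mathcal S$ of the action of $y+\tau\zeta$ is minimal at $\tau=0$. It is differentiable there, because the densities are bounded and the difference quotients of $G$ converge in $L^2$. Hence $\Pi$-a.e.\ curve solves the Euler--Lagrange equation weakly.

By mollification and the density bound, $t\mapsto G(y_t)$ is in $W^{1,2}$ and obeys the chain rule for a.e.\ curve. So $\dot y\in W^{1,2}$, and the usual computation gives $\ddot y=-\Gamma(y)(\dot y,\dot y)$.

\textbf{Step 3}: conclusion.
Write $\Delta=\bar\rho\,\mathsf P-\mathsf N$, where
\[
\mathsf P(t):=\int\chi_t\,\theta\,dy,\qquad\mathsf N(t):=\int\chi(y_t-tv)\,d\Pi .
\]
Clearly $\Delta(\pm1)=0$. Below, $\simeq$ means equality up to $C(\epsilon^2+r^4)$ in $L^1(dt)$. Put $d_t:=\bar\rho_t-\rho_t\in[0,C]$.

We use Step 2, then \eqref{eq:vel} with $\|\Gamma\|_{L^2}\le C\epsilon$, then $\|\bar\rho_t\theta-1\|_{L^2}\le C(\epsilon+r^2)$:
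\begin{align*}
\mathsf N''&=\int\big[\partial^2\chi_t(\dot y-v,\dot y-v)-d\chi_t\cdot\Gamma(\dot y,\dot y)\big]d\Pi\\
&\simeq-\int d\chi_t\cdot\Gamma(v,v)\,\rho_t\theta\,dy\\
&\simeq-\int d\chi_t\cdot\Gamma(v,v)\,dy+\int d\chi_t\cdot\Gamma(v,v)\,d_t\,\theta\,dy .
\end{align*}
Next, $\mathsf P=\int\chi+O(\epsilon)$, $\mathsf P'=O(\epsilon)$ and $\mathsf P''=-\int\partial_v\chi_t\,\partial_v\theta\,dy$. Also $\bar\rho'=O(\epsilon+r^2)$ and $\bar\rho''\simeq\kappa r^2$. Hence
\[
(\bar\rho\,\mathsf P)''\simeq-\int\partial_v\chi_t\,\partial_v\log\theta\,dy+\kappa r^2\int\chi\,dy .
\]
On the other hand, \eqref{eq:Rij} gives
\[
S\simeq\int\big[-d\chi_t\cdot\Gamma(v,v)+\partial_v\chi_t\,\partial_v\log\theta\big]dy-\kappa r^2\int\chi\,dy .
\]
Altogether $\Delta''+S\simeq-\int d\chi_t\cdot\Gamma(v,v)\,d_t\,\theta\,dy$. Since $|d\chi|^2\le C\chi$ and $d_t^2\le Cd_t$, Young's inequality bounds the last integral by $\Delta(t)/Q+CQ\epsilon^2$.
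\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}, $(2)\Rightarrow(3)\Rightarrow(1)$]
The first implication is trivial. Assume (3), and take a test datum and a constant $\kappa$ with $k(\cdot,v)>\kappa$ on $O$. Then \eqref{eq:D} holds for small $r$. Fix $\chi\not\equiv0$. We have
\[
\int\Delta\,dt=-\int\frac{1-t^2}2\,\Delta''\,dt .
\]
So \eqref{eq:exp} with $Q=1$ gives
\begin{equation}\label{eq:low}
0\le\frac12\int\Delta\,dt\le\int\frac{1-t^2}2\,S(t)\,dt+C(\epsilon^2+r^4).
\end{equation}
Divide by $r^2$ and apply Lemma \ref{lem:avg} with $\zeta=\int\frac{1-t^2}2\chi_t\,dt$. We obtain $R_{ij}v^iv^j\ge\kappa$ in $\mathcal D'(O)$. Since $k$ is continuous and $O$ can be taken arbitrarily small, $R_{ij}v^iv^j\ge k(\cdot,v)$. Hence $\Ric\ge k$.
\end{proof}

\subsection{The Ricci measure and the Einstein equations}

\begin{theorem}\label{thm:meas}
Suppose that $\Ric$ is bounded below. For every $p$ and every test datum, $\Theta_r\to R_{ij}v^iv^j$ in $\mathcal D'(O)$. The convergence holds in $L^1_{\loc}$ if $R_{ij}\in L^1_{\loc}$. It is locally uniform if $g\in C^1$ and $R_{ij}$ is continuous.
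\end{theorem}

\begin{proof}
The statement is local, so by Theorem \ref{thm:lower} we may assume \eqref{eq:D} for some $\kappa$. In the average of two test plans, the curve is determined by its initial point. So the test plan is unique. By stability of optimality it depends continuously on $x$, and the quantities below are measurable in $x$.

The curve is also determined by each of its endpoints. Thus, before normalization, the end densities of the core equal $e^{\pm\delta}$ wherever they are positive. The mass of the core is $\int_{B_{\lambda/2}}\rho_0\theta\,dy$. Inserting this in \eqref{eq:Theta} gives
\[
r^2\Theta_r=-2\log\big(e^{-\kappa r^2/2}-\bar d\,\big),\qquad
\bar d:=\frac{\int_{B_{\lambda/2}}(\bar\rho_0-\rho_0)\,\theta\,dy}{\int_{B_{\lambda/2}}\theta\,dy}\ge0 .
\]
By Lemma \ref{lem:test}, $\bar d\to0$ uniformly in $x$. Hence
\begin{equation}\label{eq:Td}
\Theta_r=\kappa+2r^{-2}\bar d\,(1+o(1)),\qquad\text{with $o(1)$ uniform in }x.
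\end{equation}

Fix $\chi$ as in Proposition \ref{prop:exp}. By \eqref{eq:low} and Lemma \ref{lem:avg}, $r^{-2}\int\Delta\,dt$ is bounded in $L^1_{\loc}(O)$. We have $\Delta(0)=-\int\frac{1-|t|}2\Delta''dt$. Letting $r\to0$ and then $Q\to\infty$ in \eqref{eq:exp}, we find
\[
r^{-2}\Big(\Delta(0)-\int\frac{1-|t|}2\,S(t)\,dt\Big)\longrightarrow0\qquad\text{in }L^1_{\loc}(O).
\]
The same argument gives local uniform convergence if $g\in C^1$ and $R_{ij}$ is continuous. By Lemma \ref{lem:avg}, in each of the three senses of the statement,
\[
r^{-2}\int\chi\,(\bar\rho_0-\rho_0)\,\theta\,dy\longrightarrow\tfrac12(R_{ij}v^iv^j-\kappa)\int\chi\,dy .
\]
Since $\bar\rho_0-\rho_0\ge0$, we can squeeze the indicator of $B_{\lambda/2}$ between two such functions $\chi$. As $\theta\to1$ uniformly, it follows that $2r^{-2}\bar d\to R_{ij}v^iv^j-\kappa$. Now use \eqref{eq:Td}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
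\textbf{(1)$\Rightarrow$(2)}. Here $\Ric$ is bounded below, so Theorems \ref{thm:lower} and \ref{thm:meas} apply.

\textbf{(2)$\Rightarrow$(3)} is trivial.

\textbf{(3)$\Rightarrow$(1)}. By Theorem \ref{thm:lower}, $\Ric$ is bounded below. Theorem \ref{thm:meas} and \eqref{eq:lim} then give $R_{ij}v^iv^j=\tilde T_{ij}v^iv^j$, locally for an open set of vectors $v$. Polarization gives $\Ric=\tilde T$.

The stronger forms of \eqref{eq:lim} are contained in Theorem \ref{thm:meas}. If $\tilde T$ is continuous, apply Theorem \ref{thm:lower} to the core with $k(w)=\tilde T(w,w)$, and use Lemma \ref{lem:test}. Locally uniformly,
\[
\tilde T(v,v)-o(1)\le\frac{\Ent(\nu_{-r})-2\Ent(\nu_0)+\Ent(\nu_r)}{r^2}\le\Theta_r .
\]
So \eqref{eq:MS} holds in the same sense as \eqref{eq:lim}.
\end{proof}

\appendix

\section{A weak Bochner inequality}

\begin{lemma}\label{lem:boch}
Assume $\Ric\ge k$. On an open set, let $u\in C^1\cap W^{2,2}_{\loc}$ satisfy $du\in\partial_v\cL_p(\Int(\cC))$. Put $X:=\partial_\xi\cH_p(x,du)$ and $A:=\partial^2_{\xi\xi}\cH_p(x,du)$. If $F:=\dv X$ is Lipschitz, then in the weak sense
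\[
\dv\big(A\,d[\cH_p(x,du)]\big)\ge dF(X)+\frac{F^2}n+k(X).
\]
\end{lemma}

\begin{proof}
For smooth $g$ and $X$ one has
\[
\dv(\nabla_XX)=X(\dv X)+\tr(\nabla X)^2+\Ric(X,X).
\]
So for $\zeta\in C_c^\infty$,
\[
\langle\Ric(X,X),\zeta\,\vol_g\rangle=\int\big[\dv(\zeta X)\dv X-\zeta\tr(\nabla X)^2-d\zeta(\nabla_XX)\big]d\vol_g .
\]
Both sides are continuous under convergence of $g$ and $X$ in $C^0\cap W^{1,2}$. Hence the identity holds in our setting. The first term on the right integrates to $-\int\zeta\,dF(X)\,d\vol_g$.

Since $\cH_p$ depends on $x$ only through the metric, the chain rule gives, a.e.,
\[
\nabla X=A\,\mathrm{Hess}\,u,\qquad d[\cH_p(x,du)]=\mathrm{Hess}\,u(X,\cdot).
\]
Thus $\nabla_XX=A\,d[\cH_p(x,du)]$. Moreover $A$ is positive definite and $\mathrm{Hess}\,u$ is symmetric. So $\nabla X$ has real eigenvalues, and $\tr(\nabla X)^2\ge F^2/n$. Take $\zeta\ge0$ and use $\Ric(X,X)\ge k(X)$.
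\end{proof}

\section{The synthetic condition for Lipschitz space-times}\label{app:B}

Let $(M,g)$ be globally hyperbolic and locally Lipschitz, with time separation $\tau$. Maximizers exist, $\tau$ is continuous, and causal diamonds of compact sets are compact \cite{KS,Sa}. Maximizers between chronologically related points are time-like, and $C^{1,1}$ in proper time \cite{GL,LLS}. By Jensen's inequality, our optimal plans on $[0,1]$ with time-like curves are exactly the lifts to such maximizers of the chronological couplings that maximize $\int\tau^p$.

We recall the definitions of \cite{CM} for compactly supported measures. A pair is \emph{strongly time-like $p$-dualisable} if it has an optimal coupling $\pi$, and the optimal couplings are exactly the causal couplings concentrated on some cyclically monotone set of chronologically related pairs. The condition $\wTCD^e_p(K,N)$ requires that every such pair of finite entropy be joined by a transport geodesic along which $e$ is semiconvex and
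\[
e''-\frac{e'^2}{N}\ge K\int\tau^2\,d\pi .
\]

\begin{proof}[Proof of Corollary \ref{cor:TCD}]
\textbf{(1)$\Rightarrow$(2)}. Lift $\pi$ to an optimal plan $\Pi$ on time-like $C^1$ curves. By inner regularity there are increasing $C^1$-compact sets $\mathcal K_j$ of such curves, with $\Pi(\mathcal K_j)\to1$, on which $\rho_0(\gamma_0)$ and $\rho_1(\gamma_1)$ are bounded. The corresponding subplans are regular with bounded ends. They satisfy \eqref{eq:linglob} with $k(w)=-Kg(w,w)$.

Their unnormalized densities increase to those of $\Pi$, and all curves lie in a compact set. So the entropies converge for every $t$, and $e$ is finite and semiconvex. Inequality \eqref{eq:linglob} passes to the limit, and we optimize in $\omega$.

\textbf{(2)$\Rightarrow$(3)} is trivial.

\textbf{(3)$\Rightarrow$(1)}. Take a test datum and $\kappa<-Kg(v,v)$ on $O$. The argument leading to \eqref{eq:low} needs only one test plan satisfying \eqref{eq:D}. Test plans form a compact set and can be modified on subintervals by gluing. By dyadic iteration it therefore suffices to prove the following. If a test plan satisfies \eqref{eq:D} at times $t_0<t_1$, then it can be changed on $(t_0,t_1)$ so that \eqref{eq:D} holds also at $t=(t_0+t_1)/2$. We follow Rajala \cite{Ra}, and write $|\cdot|$ for the measure $\theta\,dy$.

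Consider a part of the plan on $[t_0,t_1]$, of mass $m$. Its normalized ends are strongly time-like $p$-dualisable. Indeed, their optimal couplings are exactly those concentrated on the pairs $(y_{t_0},y_{t_1})$, where $y$ is a minimizer whose ends realize equality for the Kantorovich potentials of the test problem. By (3) and Lemma \ref{lem:test}, this part can be replaced by an optimal one whose midpoint $\nu$ satisfies $\Ent(\nu/m)\le\log(\bar\rho_t/m)$. By Jensen's inequality,
\begin{equation}\label{eq:BM}
|\{\nu>0\}|\ge m/\bar\rho_t .
\end{equation}

Among the midpoints $\mu$ of all admissible modifications, minimize the mass of $(\mu-\bar\rho_t\,\theta\,dy)_+$. This functional is convex and lower semicontinuous. Let $A$ be the set where the density of $\mu$ exceeds $\bar\rho_t$, together with a null set carrying the singular part. For a countable convex combination of minimizers, $A$ is the union of the individual sets. So we can choose a minimizer with $|A|$ maximal.

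Suppose that the minimum is positive. For small $\varepsilon>0$, the subset $A'\subset A$ where the density exceeds $\bar\rho_t+\varepsilon$, singular set included, has $\mu(A')>\bar\rho_t|A|$. Replace the part of the plan passing through $A'$ as above. By \eqref{eq:BM}, $\nu(A^c)>0$.

Consider $\mu':=\mu+\varepsilon'(\nu-\mu|_{A'})$ for small $\varepsilon'>0$. Its density still exceeds $\bar\rho_t$ on $A$, and its excess on $A$ has decreased by exactly $\varepsilon'\nu(A^c)$. Its excess on $A^c$ is at most $\varepsilon'\nu(A^c)$, and by minimality equality holds. So $\mu'$ is a minimizer whose density exceeds $\bar\rho_t$ on $A\cup\{\nu>0\}$. This contradicts the maximality of $|A|$. Hence the minimum is zero, as required.
\end{proof}

\end{document}
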